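\documentclass[10pt,oneside,final]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\nn}[1]{\Vert #1\Vert_{2}}
\newcommand{\rms}[1]{\vert\!\vert\!\vert #1\vert\!\vert\!\vert}

\begin{document}

\title{Free entropy dimension without deformations.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a II$_{1}$ factor which has finite generating sets of arbitrarily large microstates free entropy dimension $\delta_{0}$, and which is not a free product. The factor has an embedding into an ultraproduct of matrix algebras that can be moved continuously only by unitary conjugation. In particular, the lower estimates on $\delta_{0}$ that come from derivations have no converse: for every generating set of this factor they give at most $1$. The main tool is a system of approximate equations in unitary matrices which has very many solutions, typical ones being enclosed by a barrier of prescribed small radius.
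\end{abstract}
\maketitle

\section{Introduction.}

Voiculescu's free entropy dimension $\delta_{0}$ \cite{V94,V96} measures the size of the set of matricial approximations to a tuple in a tracial von Neumann algebra. A factor having generators with $\delta_{0}>1$ is prime, has no Cartan subalgebra and does not have property $\Gamma$ \cite{V96,Ge,Jung07}. Since the free group factors are isomorphic \cite{OAI,Shl26}, the value of $\delta_{0}$ is not an invariant of the algebra. Whether the value can exceed $1$ is an invariant, and one would like to know what it expresses.

The standard ways to prove that $\delta_{0}>1$ use a free product decomposition, possibly amalgamated over an amenable subalgebra \cite{BDJ}, or else Shlyakhtenko's method \cite{Shl09}, which integrates derivations by means of free stochastic differential equations. That method was extended by Dabrowski \cite{Dab}, and covers all finite $q$-semicircular families \cite{MS}. In each of these cases the algebra can be deformed. It is thus natural to ask if $\delta_{0}>1$ is always caused by a free product decomposition, or at least by a deformation. We show that it is not.

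\begin{thm}\label{thm:main}
There is a II$_{1}$ factor $M$, embeddable into the ultrapower of the hyperfinite II$_{1}$ factor, with the following properties.

(a) For every $r$, $M$ is generated by a finite self-adjoint tuple $Z$ with $\delta_{0}(Z)\geq r$.

(b) If $M=M_{1}*M_{2}$, then $M_{1}=\C$ or $M_{2}=\C$. More generally, if $M=M_{1}*_{B}M_{2}$ with $B$ amenable, then a corner of $M$ embeds into $M_{1}$ or into $M_{2}$ inside $M$, in Popa's sense.
\end{thm}

We know of no earlier example of a factor with $\delta_{0}>1$ that has been proved not to be a free product.

The guiding picture in \cite{Shl09} is that $\delta_{0}$ is the Minkowski dimension of the space of embeddings of $M$ into an ultraproduct, and that derivations are tangent vectors to this space. In our example the dimension is as large as we please, but there is a point through which no curve passes, apart from the obvious ones. All embeddings below preserve traces, and a path of embeddings is called continuous if it is pointwise $L^{2}$-continuous.

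\begin{thm}\label{thm:paths}
The factor $M$ is a subfactor of an ultraproduct $\Q$ of matrix algebras, in such a way that the following holds. If $\theta_{t}:M\to\Q$, $0\leq t\leq1$, is a continuous path of embeddings and $\theta_{0}$ is the inclusion, then $\theta_{t}(x)=v_{t}xv_{t}^{*}$ for an $L^{2}$-continuous path of unitaries $v_{t}\in\Q$ with $v_{0}=1$.
\end{thm}

Write $(a\otimes b)\#S=aSb$. If $S$ is a standard semicircular element free from $M$, this extends to an isometry from $L^{2}(M)\otimes L^{2}(M)$ onto the closed span of $MSM$.

\begin{thm}\label{thm:der}
Let $Z_{1},\dots,Z_{p}\in M$ and $T_{jk}\in L^{2}(M)\otimes L^{2}(M)$, $j\leq p$, $k\leq n$. Assume that there are a continuous path of embeddings $\alpha_{t}:M\to M*L(\F_{\infty})$ starting at the inclusion, and standard semicircular families $(S_{k,t})_{k\leq n}$ free from $M$, so that
\begin{equation}\label{eq:tangent}
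\Big\Vert\alpha_{t}(Z_{j})-Z_{j}-t\sum_{k}T_{jk}\#S_{k,t}\Big\Vert_{2}=o(t),\qquad t\to0.
\end{equation}
Then each column $(T_{jk})_{j\leq p}$ is a limit of columns $([\zeta,Z_{j}])_{j\leq p}$ with $\zeta\in L^{2}(M)\otimes L^{2}(M)$.
\end{thm}

The lower estimate of \cite{Shl09} is obtained by constructing paths that satisfy \eqref{eq:tangent}. It bounds $\delta_{0}(Z)$ from below by the dimension over $M\bar{\otimes}M^{o}$ of the module generated by the resulting columns. By Theorem \ref{thm:der}, this dimension is at most $1$ for every generating tuple of $M$. So the two sides of that estimate can be arbitrarily far apart, and no change of generators helps. This is in contrast with the purely algebraic theory, in which $\delta_{0}$ is bounded above in terms of derivations that are not required to be integrable or even closable \cite{CS,HKSY}.

Here is the idea of the construction. Consider an approximate equation
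\[
\mathrm{fast}(X)\approx\mathrm{slow}(X)
\]
for a tuple $X$ of unitary matrices. Suppose that the left side changes by a definite amount whenever $X$ is moved to distance $\rho$, while the right side has Lipschitz constant much smaller than $1/\rho$. Then no path of solutions starting at $X$ can reach distance $\rho$.

The left side has to detect every direction, and we use more equations than unknowns to achieve this. The difficulty is then to show that there are any solutions, let alone many. We do it in three steps.
\begin{itemize}
\item There is a fast map whose number of components does not depend on $\rho$ (Proposition \ref{prop:fast}). Its values therefore carry a bounded amount of information, per matrix entry and at a fixed precision.
\item A fixed number of Haar unitaries has arbitrarily many polynomial functions that are close to independent Gaussian matrices (Lemma \ref{lem:slow}). These are the slow maps. We choose them before $\rho$, and one of them must be nearly independent of the fast map.
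\item The joint law of $(\mathrm{fast}(X),\mathrm{slow}(X))$ is then nearly symmetric in Wasserstein distance. So two Haar distributed tuples can be coupled in such a way that $\mathrm{fast}(X)\approx\mathrm{slow}(X')$ and $\mathrm{fast}(X')\approx\mathrm{slow}(X)$ (Proposition \ref{prop:barrier}).
\end{itemize}
The new variables are again Haar distributed, so they can be enclosed in their turn. Repeating this at all scales produces $M$.

Several ideas come from elsewhere. The barrier is an instance of the overlap gap phenomenon for random constraint problems \cite{Gam}. The closest precedent for Theorem \ref{thm:main} is in ergodic theory: Austin, Bowen and Shriver \cite{ABS} use shattering of model spaces to obtain an action of positive sofic entropy with no direct Bernoulli factor. That a small perturbation of generators can control the value of a long word is the mechanism of \cite{OAI,Shl26}. Our version of it uses Brownian motion and a martingale comparison as in \cite{EMZ}. Smoothing and relative entropy are used in place of a net, as in \cite{Oli}. The isomorphism theorem of \cite{OAI} is used only to see that $M$ is finitely generated.

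Two questions are left open. We do not produce generators of $M$ with finite free entropy $\chi$. Also, Theorem \ref{thm:der} concerns derivations that can be integrated inside $M*L(\F_{\infty})$. We do not prove that $M$ is $L^{2}$-rigid in Peterson's sense \cite{Pet}, which would involve all closable derivations.

\section{Long words in unitary matrices.}

\subsection{Notation.}

We write $\tr$ for the normalized trace on $M_{N}$, and $\Vert\cdot\Vert$ for the operator norm. The $L^{2}$ norm of a tuple is \emph{averaged} over its entries: $\nn{(x_{1},\dots,x_{n})}^{2}=\frac{1}{n}\sum\tr(x_{j}^{*}x_{j})$. For a random tuple we put $\rms{x}=(\E\nn{x}^{2})^{1/2}$, and $W_{2}$ is the corresponding Wasserstein distance between laws of random tuples.

A \emph{Gaussian $n$-tuple} consists of $n$ independent matrices with independent complex Gaussian entries of variance $1/N$. Its law $\gamma_{n}$ is the isotropic Gaussian measure in real dimension $2nN^{2}$ with $\rms{G}=1$.

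Brownian motion on $U(N)^{d}$ is the solution of
\[
dX_{i}=\ii\,dH_{i}\,X_{i}-\tfrac{1}{2}X_{i}\,dt,\qquad i=1,\dots,d,
\]
where the $H_{i}$ are independent Hermitian Brownian motions with $dH_{i}\,a\,dH_{i}=\tr(a)\,dt$. It preserves Haar measure, and $\rms{X(t)-X(0)}^{2}\leq t$. Let $\mathcal{L}$ be its generator.

Let $w$ be a product of letters $X_{i}^{\pm1}$ and of constant unitaries. Mark the place to the left of each letter $X_{i}$ and to the right of each letter $X_{i}^{-1}$. If there are $n$ marks, It\^o's formula gives
\begin{equation}\label{eq:ito}
\mathcal{L}w=-\frac{n}{2}w+\sum\pm\tr(w'')\,w'w'''.
\end{equation}
The sum is over pairs of marks belonging to the same variable, and $w=w'w''w'''$ is cut at these two marks.

\subsection{Many nearly independent Gaussian functions.}

The point of the next lemma is that $d$ does not depend on $n$. Note that every $f\in\C\F_{d}$ is an $L^{2}$-Lipschitz function on $U(N)^{d}$, with a constant independent of $N$.

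\begin{lem}\label{lem:slow}
For every $\varepsilon>0$ there is a $d$ with the following property. For every $n$ there are $f_{1},\dots,f_{n}\in\C\F_{d}$ so that, for all large $N$, a Haar distributed $X\in U(N)^{d}$ can be coupled with a Gaussian $n$-tuple $G$ satisfying $\rms{f_{l}(X)-G_{l}}\leq\varepsilon$ for all $l$.
\end{lem}

\begin{proof}
By taking real and imaginary parts, it is enough to find self-adjoint $f_{l}$ and independent GUE matrices $G_{l}$ with $\limsup_{N}\rms{f_{l}(X)-G_{l}}<\varepsilon$.

\emph{Step 1: a word.} Let $w=s_{1}\cdots s_{\ell}$ be a positive word in two free generators, and let $p_{a}=s_{1}\cdots s_{a-1}$. Put
\[
K=\sum_{a,b\,:\,s_{a}=s_{b}}p_{a}p_{b}^{-1}\in\C\F_{2}.
\]
The coefficient of the identity is $\ell$. We claim that for every $\ell$ there is a $w$ with $\nn{K}^{2}\leq\frac{5}{2}\ell^{2}$.

Choose the letters independently and uniformly. Suppose that $a\neq b$ and $p_{a}p_{b}^{-1}=p_{a'}p_{b'}^{-1}$. Then $p_{a'}^{-1}p_{a}=p_{b'}^{-1}p_{b}$, so $a-a'=b-b'=h$ for some $h$, and the corresponding subwords agree. Together with $s_{a}=s_{b}$ and $s_{a'}=s_{b'}$, this has probability $2^{-|h|-1}$. Hence $\E\nn{K}^{2}\leq\ell^{2}+\ell^{2}\sum_{h\in\mathbb{Z}}2^{-|h|-1}=\frac{5}{2}\ell^{2}$.

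\emph{Step 2: an approximate Ornstein--Uhlenbeck process.} Let $d=2q$, and divide the variables into $q$ pairs. Let $w_{j}$ be the word $w$ in the $j$-th pair, and set
\[
y=(2q)^{-1/2}\sum_{j=1}^{q}(w_{j}+w_{j}^{-1}).
\]
Run Brownian motion from a Haar distributed $X(0)$. The trace of a nontrivial word in Haar unitaries tends to zero in mean square \cite{V98}. So \eqref{eq:ito} gives
\begin{equation}\label{eq:ou}
dy=J\,dH-\tfrac{\ell}{2}\,y\,dt+r\,dt,\qquad\rms{r}\to0\textrm{ as }N\to\infty.
\end{equation}
Here $J=J(X)$ is a real-linear map from Hermitian $d$-tuples to Hermitian matrices. We give its domain the direct sum inner product.

Denote left and right multiplication by $\mathsf{L}$ and $\mathsf{R}$. The component of $J$ at a variable $x$ in the $j$-th pair is
\[
\ii(2q)^{-1/2}D_{j}\sum_{a\,:\,s_{a}=x}\Ad(p_{a}),\qquad D_{j}=\mathsf{R}_{w_{j}}-\mathsf{L}_{w_{j}^{-1}}.
\]
Therefore
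\[
A:=\frac{1}{\ell}JJ^{*}=\frac{1}{q}\sum_{j}A_{j},\qquad A_{j}=\frac{1}{2\ell}D_{j}K_{j}D_{j}^{*},
\]
where $K_{j}$ is the image under $\Ad$ of $K$, written in the $j$-th pair.

Since $N^{-2}\Tr(\mathsf{L}_{g}\mathsf{R}_{h})=\tr(g)\tr(h)$, the limiting normalized traces of such operators are computed in the group algebra of $\F_{d}\times\F_{d}^{op}$ with its canonical trace. There $\nn{A_{j}}^{2}\leq10$, by Step 1 and $\Vert D_{j}\Vert\leq2$. We have $D_{j}^{*}D_{j}=2-\mathsf{L}_{w_{j}}\mathsf{R}_{w_{j}}-\mathsf{L}_{w_{j}^{-1}}\mathsf{R}_{w_{j}^{-1}}$, and $K_{j}$ is supported on elements $\mathsf{L}_{g}\mathsf{R}_{g^{-1}}$. So $A_{j}$ has trace $1$. The elements $A_{j}-1$ have disjoint supports. We conclude that
\begin{equation}\label{eq:A}
\limsup_{N\to\infty}\E\,N^{-2}\Tr\,(A-1)^{2}\leq10/q.
\end{equation}

Write $J=\sqrt{\ell}\,A^{1/2}U$ with $U$ a measurably chosen co-isometry. By L\'evy's theorem, $W=\int U\,dH$ is a Hermitian Brownian motion independent of everything given at time zero. Let $t=T/\ell$, let $G_{0}$ be an independent GUE matrix, and put
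\[
G=e^{-T/2}G_{0}+\sqrt{\ell}\int_{0}^{t}e^{-\ell(t-s)/2}\,dW(s).
\]
This is a GUE matrix, independent of the data at time zero. Now solve the linear equation \eqref{eq:ou}. It\^o's isometry, \eqref{eq:A} and the inequality $(\sqrt{a}-1)^{2}\leq(a-1)^{2}$ give
\[
\limsup_{N\to\infty}\rms{y(X(t))-G}\leq2e^{-T/2}+\sqrt{10/q}.
\]
Fix $q$ and $T$ so that the right side is less than $\varepsilon$. They do not depend on $\ell$.

\emph{Step 3: induction.} Suppose that $f_{1},\dots,f_{n}$ have been found, together with a coupling of $X(0)$ and $G_{1},\dots,G_{n}$. Carry out Step 2 with independent noise. The tuple $X(t)$ is Haar distributed and $\rms{X(t)-X(0)}^{2}\leq T/\ell$. If $\ell$ is large, the strict estimates for $f_{1},\dots,f_{n}$ therefore remain true with $X(t)$ in place of $X(0)$. Take $f_{n+1}=y$ and $G_{n+1}=G$.
\end{proof}

\subsection{A map that magnifies every small perturbation.}

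\subsubsection{A rigid family of matrices.}

Let $\Gamma=SL_{3}(\mathbb{Z})$, with a finite symmetric generating set $\Sigma$. By property (T) \cite{BHV}, there is a $\kappa\in(0,1]$ so that
\begin{equation}\label{eq:T}
\avg_{s\in\Sigma}\Vert s\xi-\xi\Vert^{2}\geq\kappa\Vert\xi\Vert^{2}
\end{equation}
in every unitary representation, for every $\xi$ orthogonal to the invariant vectors.

From now on $N=p^{2}+p$ with $p$ prime. Let $\pi_{N}$ be the representation of $\Gamma$ on the functions of sum zero on the projective plane over $\mathbb{Z}/p$. The action on the plane is doubly transitive, so $\pi_{N}$ is irreducible. Thus \eqref{eq:T} applies to $\Ad\pi_{N}$ on matrices of trace zero. An element $g\neq e$ fixes at most $p+2$ points when $p$ is large, so $\tr\pi_{N}(g)\to0$.

Fix $g_{0}\in\Gamma$ of infinite order. Given $m$, let $e_{1},\dots,e_{m}$ be the spectral projections of $\pi_{N}(g_{0})$ for a partition of the circle into $m$ equal arcs. Then $\tr e_{j}\to1/m$.

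\subsubsection{Random words.}

Define a random letter $y$ as follows. With probability $1/2$ it is $1$. With probability $1/4$ it is uniform in $\Sigma$, and with probability $1/4$ it is uniform in $\{x_{1}^{\pm1},\dots,x_{d}^{\pm1}\}$. We evaluate letters at $X\in U(N)^{d}$ by $s\mapsto\pi_{N}(s)$ and $x_{i}\mapsto X_{i}$.

Given $L$, choose a list of words $w_{1},\dots,w_{m}$, with repetitions, so that a uniformly chosen member is a string of $L$ independent random letters. The number $m$ depends on $d$ and $L$, but not on $N$.

\begin{lem}\label{lem:words}
There is a constant $C_{1}\geq1$, depending only on $\kappa$, so that for $N\geq L$ and all $X,Y\in U(N)^{d}$,
\begin{align}
\avg_{j}\nn{w_{j}(Y)-w_{j}(X)}^{2}&\geq2-2\exp\big(-\kappa L\nn{Y-X}^{2}/96\big),\label{eq:expand}\\
\avg_{j}\Vert(\mathcal{L}w_{j})(Y)\Vert&\leq C_{1}L.\label{eq:smooth}
\end{align}
\end{lem}

\begin{proof}
Consider the operator $\Phi_{Y,X}(\xi)=\E\,y(Y)\,\xi\,y(X)^{*}$ on $M_{N}$. The law of $y$ is symmetric and gives mass $1/2$ to $1$, so $0\leq\Phi_{Y,X}\leq1$. Writing $\xi^{\circ}=\xi-\tr\xi$, we have
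\begin{equation}\label{eq:form}
\langle(1-\Phi_{Y,X})\xi,\xi\rangle\geq\tfrac{1}{8}\Big(\kappa\nn{\xi^{\circ}}^{2}+\avg_{i}\nn{Y_{i}\xi-\xi X_{i}}^{2}\Big).
\end{equation}
Since $|\tr\xi|\,\nn{Y_{i}-X_{i}}\leq\nn{Y_{i}\xi-\xi X_{i}}+2\nn{\xi^{\circ}}$, we also have
\[
\nn{Y-X}^{2}\nn{\xi}^{2}\leq2\avg_{i}\nn{Y_{i}\xi-\xi X_{i}}^{2}+12\nn{\xi^{\circ}}^{2}.
\]
Hence $1-\Phi_{Y,X}\geq\kappa\nn{Y-X}^{2}/96$. The left side of \eqref{eq:expand} equals $2-2\langle\Phi_{Y,X}^{L}1,1\rangle$, and \eqref{eq:expand} follows.

By \eqref{eq:form}, $\Phi_{Y,Y}\leq\beta:=1-\kappa/8$ on matrices of trace zero. So the trace norm of $\Phi_{Y,Y}^{n}$ is at most $1+N^{2}\beta^{n}$. If $u$ is a product of $n$ independent letters and $v$ is a fixed unitary, then
\[
\E|\tr(v\,u(Y))|^{2}=N^{-2}\Tr(\Ad(v)\,\Phi_{Y,Y}^{n})\leq N^{-2}+\beta^{n}.
\]
In the term of \eqref{eq:ito} coming from positions $a<b$, condition on the letters in these two positions. The expected norm of that term is then at most $N^{-1}+\beta^{(b-a-1)/2}$. Summing gives \eqref{eq:smooth} with $C_{1}=1+(1-\sqrt{\beta})^{-1}$.
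\end{proof}

\subsubsection{Sampling the words.}

By \eqref{eq:expand}, the list of all the words magnifies distances by about $\sqrt{L}$. This list is far too long for our purposes. We therefore look at each word only on a small random subspace. For $X\in U(N)^{d}$, define
\[
\R_{X}:M_{N}\to M_{N},\qquad\R_{X}(G)=\sum_{j=1}^{m}e_{j}\,G\,w_{j}(X).
\]
This is a unitary operator for $\nn{\cdot}$, so it preserves the Gaussian measure. We apply it to tuples entry by entry.

\begin{prop}\label{prop:fast}
There are constants $r_{0}$ and $C_{0}$, depending only on $\kappa$, with the following property. Fix $d$, $L$ and $k\geq C_{0}d$, and put $\rho=r_{0}/\sqrt{L}$. Let $X\in U(N)^{d}$, and let $G$ be a Gaussian $k$-tuple. Then, with probability tending to $1$ as $N\to\infty$, uniformly in $X$,
\[
\nn{\R_{Y}(G)-\R_{X}(G)}>\tfrac{1}{4}\quad\textrm{for all }Y\in U(N)^{d}\textrm{ with }\rho\leq\nn{Y-X}\leq2\rho.
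\]
\end{prop}

\begin{proof}
Choose $r_{0}\geq1$ with $\exp(-\kappa r_{0}^{2}/384)\leq1/4$. Put $\eta=1/(256C_{1})$ and $t=\eta/L$. For $Y\in U(N)^{d}$, let $\mu_{Y}$ be the law at time $t$ of Brownian motion started at $Y$. Define
\[
\mathcal{E}_{G}=\big\{ Y'\in U(N)^{d}:\ \nn{Y'-X}\geq\rho/2,\quad\nn{\R_{Y'}(G)-\R_{X}(G)}\leq\tfrac{1}{2}\big\}.
\]

\emph{Step 1: $\mathcal{E}_{G}$ is small for $\mu_{X}$.} Fix $Y'$ with $\nn{Y'-X}\geq\rho/2$. Put $a_{j}=w_{j}(Y')-w_{j}(X)$ and $F(G)=\nn{\sum_{j}e_{j}Ga_{j}}$. By \eqref{eq:expand}, $\avg_{j}\nn{a_{j}}^{2}\geq3/2$. Hence, for large $N$,
\[
\E F^{2}=\sum_{j}\tr(e_{j})\nn{a_{j}}^{2}\geq1.
\]
The function $F$ is $2$-Lipschitz, since $\Vert a_{j}\Vert\leq2$. By Gaussian concentration in dimension $2kN^{2}$, its variance tends to zero, so $\E F\geq0.9$ for large $N$, and
\[
\mathbb{P}(F\leq\tfrac{1}{2})\leq\exp\big(-2kN^{2}(0.4)^{2}/8\big)=e^{-kN^{2}/25}.
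\]
Integrate over $Y'$ and use Markov's inequality. With probability tending to $1$, we get the first of the conditions
\begin{equation}\label{eq:goodG}
\mu_{X}(\mathcal{E}_{G})\leq e^{-kN^{2}/50},\qquad\nn{e_{j}G}^{2}\leq2/m\quad(j\leq m).
\end{equation}
The second holds with probability tending to $1$ by the law of large numbers. Fix a $G$ satisfying \eqref{eq:goodG}. Suppose for a contradiction that some $Y$ has $\rho\leq\nn{Y-X}\leq2\rho$ and $\nn{\R_{Y}(G)-\R_{X}(G)}\leq1/4$.

\emph{Step 2: $\mathcal{E}_{G}$ is large for $\mu_{Y}$.} Let $Y'$ have law $\mu_{Y}$. For any matrix $g$ and any unitaries $u,u'$,
\[
\nn{g(u'-u)}^{2}=2\operatorname{Re}\tr\big(g^{*}g\,(u-u')u^{*}\big).
\]
The right side is affine in $u'$. Using \eqref{eq:goodG} and then \eqref{eq:smooth}, we obtain
\[
\E\nn{\R_{Y'}(G)-\R_{Y}(G)}^{2}\leq4\avg_{j}\Vert\E\,w_{j}(Y')-w_{j}(Y)\Vert\leq4C_{1}Lt=\tfrac{1}{64}.
\]
So $\nn{\R_{Y'}(G)-\R_{Y}(G)}>1/4$ has probability at most $1/4$. The event $\nn{Y'-Y}>\rho/2$ has probability at most $4t/\rho^{2}\leq1/4$. Thus $\mu_{Y}(\mathcal{E}_{G})\geq1/2$.

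\emph{Step 3: the two measures are close.} Write $Y_{i}=e^{\ii h_{i}}X_{i}$ with $h_{i}=h_{i}^{*}$ and $\nn{h_{i}}\leq\frac{\pi}{2}\nn{Y_{i}-X_{i}}$. Let $B(s)$ be Brownian motion started at the identity. The process $B_{i}(s)e^{\ii sh_{i}/t}X_{i}$ starts at $X$ and has law $\mu_{Y}$ at time $t$. It solves the Brownian equation with $dH_{i}$ replaced by $dH_{i}+t^{-1}B_{i}h_{i}B_{i}^{*}\,ds$.

The process $H_{i}$ is a standard Brownian motion for the norm $N\nn{\cdot}$. Adding an adapted drift costs at most half of its expected energy in relative entropy (see \cite{Leh}). So
\[
\operatorname{Ent}(\mu_{Y}\mid\mu_{X})\leq\frac{N^{2}}{2t}\sum_{i}\nn{h_{i}}^{2}\leq\frac{\pi^{2}r_{0}^{2}}{2\eta}\,dN^{2}.
\]
On the other hand, $\mu'(\mathcal{E})\log(1/\mu(\mathcal{E}))\leq\operatorname{Ent}(\mu'\mid\mu)+\log2$ for any probability measures $\mu,\mu'$ and any event $\mathcal{E}$. Steps 1 and 2 now give
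\[
\frac{kN^{2}}{100}\leq\frac{\pi^{2}r_{0}^{2}}{2\eta}\,dN^{2}+\log2.
\]
This is false if $k\geq C_{0}d$ with $C_{0}=1000r_{0}^{2}/\eta$.
\end{proof}

\section{Existence of barriers.}

We first record that a random tuple cannot depend appreciably on each of many independent ones.

\begin{lem}\label{lem:pigeon}
Let $G^{1},\dots,G^{n}$ be independent Gaussian $k$-tuples. Let $V$ be any random $k$-tuple on the same probability space with $\rms{V}\leq1$. Then for some $b\leq n$,
\[
W_{2}\big(\operatorname{law}(G^{b},V),\ \gamma_{k}\otimes\operatorname{law}(V)\big)\leq3n^{-1/4}.
\]
\end{lem}

\begin{proof}
Let $D=2kN^{2}$ and $s=n^{-1/4}$. Put $V'=V+sG^{0}$, where $G^{0}$ is a Gaussian tuple independent of everything else. Write $I$ for mutual information. Independence of the $G^{b}$, the data processing inequality and the capacity bound for a Gaussian channel give
\[
\sum_{b}I(G^{b};V')\leq I((G^{b})_{b};V')\leq I(V;V')\leq\frac{D}{2s^{2}}.
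\]
Choose $b$ with $I(G^{b};V')\leq D/(2s^{2}n)$. In our normalization, Talagrand's inequality \cite{Tal} reads $W_{2}(\nu,\gamma_{k})^{2}\leq\frac{2}{D}\operatorname{Ent}(\nu\mid\gamma_{k})$. Apply it to the conditional law of $G^{b}$ given $V'$. It shows that $\operatorname{law}(G^{b},V')$ is within $1/(s\sqrt{n})=s$ of $\gamma_{k}\otimes\operatorname{law}(V')$. Replacing $V'$ by $V$ in both laws costs at most $2s$.
\end{proof}

We now fix the parameters, in the following order.
\begin{itemize}
\item Let $\varepsilon=10^{-4}$, and let $d$ be given by Lemma \ref{lem:slow}.
\item Fix integers $k\geq C_{0}d$ and $n_{0}\geq(3/\varepsilon)^{4}$.
\item Apply Lemma \ref{lem:slow} with $n=kn_{0}$, and group the resulting functions into $k$-tuples $f^{1},\dots,f^{n_{0}}$. Let $\lambda$ be a Lipschitz constant for all the $f^{b}$.
\end{itemize}
None of these choices involves $L$. We consider only those $L$ for which $\rho=r_{0}/\sqrt{L}$ satisfies $4\lambda\rho\leq1/100$.

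Let $\mathbf{X}=(X_{1},X_{2},X_{3},X_{4})$ be a quadruple of elements of $U(N)^{d}$; from here on, subscripts on $X$ label whole $d$-tuples. Put $\operatorname{dist}(\mathbf{X},\mathbf{Y})=\max_{i}\nn{X_{i}-Y_{i}}$. Let $i\mapsto i'$ be the permutation $(12)(34)$, and let $i\mapsto i''$ be $(13)(24)$. For indices $b_{1},\dots,b_{4},c\leq n_{0}$, define
\begin{equation}\label{eq:Theta}
\Theta(\mathbf{X})=\max_{i\leq4}\big\Vert\R_{X_{i}}\big(f^{b_{i}}(X_{i'})\big)-f^{c}(X_{i''})\big\Vert_{2}.
\end{equation}
We say that $\mathbf{X}$ is \emph{enclosed} if
\[
\Theta(\mathbf{X})\leq\tfrac{1}{100},\qquad\textrm{and}\qquad\Theta(\mathbf{Y})\geq\tfrac{1}{5}\ \textrm{ whenever }\ \rho\leq\operatorname{dist}(\mathbf{X},\mathbf{Y})\leq2\rho.
\]

\begin{prop}\label{prop:barrier}
For each $L$ as above and all large $N$, there are indices $b_{1},\dots,b_{4},c$ and a random quadruple $\mathbf{X}$ so that each $X_{i}$ is Haar distributed and $\mathbf{X}$ is enclosed with probability at least $1/2$.
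\end{prop}

\begin{proof}
Take two independent copies $(X_{i},G_{i}^{1},\dots,G_{i}^{n_{0}})$, $i=1,2$, of the coupling in Lemma \ref{lem:slow}. Thus for each $i$ the $G_{i}^{b}$ are independent Gaussian $k$-tuples, and $\rms{f^{b}(X_{i})-G_{i}^{b}}\leq\varepsilon$.

Put $b_{1}=1$ and $V_{1}=\R_{X_{1}}(G_{2}^{1})$. This is a Gaussian tuple, because $G_{2}^{1}$ is independent of $X_{1}$. Likewise, the tuples $\R_{X_{2}}(G_{1}^{b})$, $b\leq n_{0}$, are independent and Gaussian. By Lemma \ref{lem:pigeon} we can choose $b_{2}$ so that $V_{2}=\R_{X_{2}}(G_{1}^{b_{2}})$ satisfies
\[
W_{2}(\operatorname{law}(V_{1},V_{2}),\gamma_{2k})\leq\varepsilon.
\]
Next apply Lemma \ref{lem:pigeon} to $(V_{1},V_{2})$ and the independent Gaussian $2k$-tuples $(G_{1}^{c},G_{2}^{c})$, $c\leq n_{0}$. We obtain a $c$ for which
\[
W_{2}(\operatorname{law}(V_{1},V_{2},G_{1}^{c},G_{2}^{c}),\gamma_{4k})\leq2\varepsilon.
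\]

The measure $\gamma_{4k}$ is unchanged if the two halves are interchanged. So there is a second copy of the whole construction, with subscripts $3,4$ in place of $1,2$ and with $b_{3}=b_{1}$, $b_{4}=b_{2}$, coupled to the first so that
\[
\rms{(V_{1},V_{2},G_{1}^{c},G_{2}^{c})-(G_{3}^{c},G_{4}^{c},V_{3},V_{4})}\leq4\varepsilon.
\]
In particular $\rms{V_{i}-G_{i''}^{c}}\leq8\varepsilon$ for all $i$. Since $\R_{X_{i}}$ is an isometry, each of the four differences in \eqref{eq:Theta} has $\rms{\cdot}$ at most $10\varepsilon$.

By Markov's inequality, the following hold with probability at least $0.9$:
\[
\Theta(\mathbf{X})\leq\tfrac{1}{100},\qquad\nn{f^{b_{i}}(X_{i'})-G_{i'}^{b_{i}}}\leq\tfrac{1}{100}\quad(i\leq4).
\]
Moreover, $G_{i'}^{b_{i}}$ is independent of $X_{i}$. So with probability tending to $1$, the conclusion of Proposition \ref{prop:fast} holds for all four pairs $(X_{i},G_{i'}^{b_{i}})$.

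Suppose that all of this happens, and let $\rho\leq\operatorname{dist}(\mathbf{X},\mathbf{Y})\leq2\rho$. Choose an $i$ at which the distance is attained, and write $G=G_{i'}^{b_{i}}$. Then
\begin{align*}
\tfrac{1}{4}<\nn{\R_{Y_{i}}(G)-\R_{X_{i}}(G)}&\leq\nn{G-f^{b_{i}}(Y_{i'})}+\Theta(\mathbf{Y})+\nn{f^{c}(Y_{i''})-f^{c}(X_{i''})}\\
&\qquad+\Theta(\mathbf{X})+\nn{f^{b_{i}}(X_{i'})-G}\\
&\leq\Theta(\mathbf{Y})+\tfrac{3}{100}+4\lambda\rho.
\end{align*}
Hence $\Theta(\mathbf{Y})\geq1/5$.
\end{proof}

Fix a sequence of allowed values $L_{l}\to\infty$, with radii $\rho_{l}\to0$. For each $l$ and large $N$, fix indices as in Proposition \ref{prop:barrier}, and let $\mathcal{C}_{l,N}$ be the corresponding set of enclosed quadruples.

Call a sequence of sets $E_{N}\subset U(N)^{d}$ \emph{large} if the $E_{N}$ contain Borel sets whose Haar measure tends to $1$.

\begin{lem}\label{lem:extend}
Let $(E_{N})$ be large and fix $l$. Let $E_{N}'$ be the set of those $X$ for which there are $X_{2},X_{3},X_{4}\in E_{N}$ with $\operatorname{dist}((X,X_{2},X_{3},X_{4}),\mathcal{C}_{l,N})\leq N^{-1/2}$. Then $(E_{N}')$ is large.
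\end{lem}

\begin{proof}
The random quadruple of Proposition \ref{prop:barrier} has Haar marginals. So for large $N$, it lies with probability at least $1/4$ in a compact set of enclosed quadruples whose last three entries belong to $E_{N}$. The projection of this set to the first entry has Haar measure at least $1/4$. By concentration of measure on $U(N)^{d}$ \cite{MM}, the $N^{-1/2}$-neighborhood of this projection has measure tending to $1$. That neighborhood is contained in $E_{N}'$.
\end{proof}

\section{The factor and its free entropy dimension.}

\subsection{A forest of variables.}

Let $\mathcal{T}$ be the forest with roots $1,2,\dots$, in which every vertex $v$ has the children $(v,l,i)$ for $l\geq1$ and $i=2,3,4$. Let $\mathcal{T}_{n}$ be the finite subforest obtained from the first $n$ roots in at most $n$ generations, using only $l\leq n$.

A \emph{labelling} assigns an element $X_{v}\in U(N)^{d}$ to each vertex. We write
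\[
\mathbf{X}_{v,l}=(X_{v},X_{(v,l,2)},X_{(v,l,3)},X_{(v,l,4)}).
\]
Together with $\pi_{N}$, a labelling defines a representation of the countable group $\Lambda=\Gamma*(*_{v\in\mathcal{T}}\F_{d})$. We call its normalized character the character of the labelling. The tracial states on $C^{*}(\Lambda)$ form a compact metrizable space.

Enumerate the nontrivial elements of $\Gamma*\F_{d}$. Let $E_{N}^{n}$ be the set of $X\in U(N)^{d}$ for which the first $n$ of these elements, evaluated at $(\pi_{N},X)$, have normalized trace of modulus less than $1/n$. By asymptotic freeness \cite{V98}, the sequence $(E_{N}^{n})_{N}$ is large. Call a labelling \emph{$n$-good} if
\begin{itemize}
\item $X_{v}\in E_{N}^{n}$ for all $v\in\mathcal{T}_{n}$;
\item $\operatorname{dist}(\mathbf{X}_{v,l},\mathcal{C}_{l,N})\leq N^{-1/2}$ whenever all four vertices involved belong to $\mathcal{T}_{n}$.
\end{itemize}

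Fix $n$, and apply Lemma \ref{lem:extend} from the leaves of $\mathcal{T}_{n}$ towards the roots. Finite intersections of large sequences are large, and distinct families of children impose no conditions on each other. We obtain a large sequence of sets so that any $n$ members of the $N$-th set are the first $n$ root labels of an $n$-good labelling.

Choose $n_{N}\to\infty$ slowly enough that a subset of $(U(N)^{d})^{n_{N}}$ of Haar measure at least $1/2$ consists of root labels of $n_{N}$-good labellings. For an open set $O$ of tracial states, let $\nu_{N}(O)$ be the outer Haar measure of the set of first $n_{N}$ root labels of $n_{N}$-good labellings with character in $O$.

The function $\nu_{N}$ is subadditive, and is at least $1/2$ on the whole space for large $N$. By compactness, there is a tracial state $\tau$ so that
\begin{equation}\label{eq:support}
\limsup_{N\to\infty}\nu_{N}(O)>0\quad\textrm{for every open neighborhood }O\textrm{ of }\tau.
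\end{equation}
Indeed, otherwise finitely many open sets with $\nu_{N}(O)\to0$ would cover the space.

Choose a sequence of dimensions $N\to\infty$ and $n_{N}$-good labellings whose characters converge to $\tau$. Let $\Q$ be the tracial ultraproduct of these matrix algebras along a free ultrafilter. Denote by $u_{g}$ ($g\in\Gamma$) and $X_{v}$ ($v\in\mathcal{T}$) the resulting unitaries and $d$-tuples of unitaries in $\Q$. We set
\[
P=W^{*}(u_{g}:g\in\Gamma),\qquad M=W^{*}(P,X_{v}:v\in\mathcal{T})\subset\Q.
\]
Thus $M$ is the von Neumann algebra of the trace $\tau$ on $C^{*}(\Lambda)$. The construction has the following properties.
\begin{enumerate}
\item[(i)] $P\cong L(\Gamma)$ is a II$_{1}$ factor, and $P'\cap\Q=\C$ by \eqref{eq:T}. Hence $M$ is a II$_{1}$ factor.
\item[(ii)] Each $X_{v}$ is a free family of Haar unitaries, free from $P$.
\item[(iii)] Each $\mathbf{X}_{v,l}$ is represented by a sequence of quadruples in $\mathcal{C}_{l,N}$.
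\item[(iv)] For each $m$, the matrices $e_{1},\dots,e_{m}$ represent spectral projections of the Haar unitary $u_{g_{0}}$. In particular, these projections lie in $P$.
\end{enumerate}

\subsection{Finite generation.}

\begin{lem}\label{lem:fg}
The factor $M$ is generated by $P$ and two self-adjoint elements.
\end{lem}

\begin{proof}
List the vertices as $v_{1},v_{2},\dots$. Choose pairwise orthogonal projections $p_{j}\in P$ of trace $2^{-j}$, and unital matrix subalgebras $D_{j}\subset P$ in which $p_{j}$ is minimal. By (ii), the algebra $Q_{j}=W^{*}(D_{j},X_{v_{j}})$ is $D_{j}*L(\F_{d})$. By \cite{Dyk}, $p_{j}Q_{j}p_{j}\cong L(\F_{4^{j}d})$.

By \cite{OAI} (see also \cite{Shl26}), $L(\F_{r})\cong L(\F_{2})$ for all integers $r\geq2$. So $p_{j}Q_{j}p_{j}$ is generated by two self-adjoint contractions $a_{j}$ and $b_{j}$. Put $a=\sum a_{j}$ and $b=\sum b_{j}$. Then $a_{j}=p_{j}a$ and $b_{j}=p_{j}b$, so $W^{*}(P,a,b)$ contains every $Q_{j}$.
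\end{proof}

\subsection{The lower estimate.}

We use Jung's formula \cite{Jung03}:
\[
\delta_{0}(Z)=\limsup_{s\to0}\frac{1}{|\log s|}\ \inf_{\mathcal{U}}\ \limsup_{N\to\infty}\frac{1}{N^{2}}\log K_{s}(\mathcal{U}_{N}).
\]
Here $\mathcal{U}$ ranges over neighborhoods of the law of $Z$, the set $\mathcal{U}_{N}$ consists of the self-adjoint $N\times N$ microstates with law in $\mathcal{U}$, and $K_{s}$ is the covering number by $L^{2}$-balls of radius $s$. Restricting $N$ to a subsequence can only lower the right side.

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
By Lemma \ref{lem:fg}, $M$ has a finite self-adjoint generating tuple $Z^{0}$. Fix $n$. Let $Z$ consist of $Z^{0}$ and the real and imaginary parts of the $nd$ unitaries at the first $n$ roots.

Fix a neighborhood $\mathcal{U}$ of the law of $Z$. By Kaplansky's theorem, we can approximate the entries of $Z^{0}$ in $L^{2}$ by images of self-adjoint elements of $C^{*}(\Lambda)$ of no larger norm. Hence there is an open neighborhood $O$ of $\tau$ with the following property: every labelling with character in $O$ gives a point of $\mathcal{U}_{N}$ whose last entries are the real and imaginary parts of its first $n$ root labels.

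By \eqref{eq:support}, there is a $c>0$ so that, for infinitely many $N$, these root labels fill a subset of $U(N)^{nd}$ of outer Haar measure at least $c$. An $L^{2}$-ball of radius $s$ in $U(N)^{nd}$ has measure at most $(Cs)^{ndN^{2}}$, with $C$ independent of $s$ and $N$ \cite{Sz}. Therefore $K_{s}(\mathcal{U}_{N})\geq c\,(C's)^{-ndN^{2}}$ for infinitely many $N$, where $C'$ does not depend on $s$, $N$ or $\mathcal{U}$. It follows that $\delta_{0}(Z)\geq nd$.

Finally, $M\subset\Q$ has microstates, so it embeds into the ultrapower of the hyperfinite II$_{1}$ factor.
\end{proof}

\section{Absence of deformations.}

\subsection{Paths of embeddings.}

\begin{lem}\label{lem:gap}
Let $\theta:M\to\Q$ be an embedding which is the identity on $P$. Then for all $v$ and $l$,
\[
\operatorname{dist}(\theta(\mathbf{X}_{v,l}),\mathbf{X}_{v,l})\notin(\rho_{l},2\rho_{l}).
\]
\end{lem}

\begin{proof}
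Fix $v$ and $l$. The indices in \eqref{eq:Theta} take finitely many values, so they are constant along the ultrafilter. Formula \eqref{eq:Theta} then defines $\Theta$ on quadruples in $\Q$, as the limit of its values on representing sequences.

By (iv), the differences in \eqref{eq:Theta} are polynomials in the unitaries and their adjoints, with coefficients in $P$. Since $\theta$ fixes $P$ and preserves the trace, (iii) gives
\[
\Theta(\theta(\mathbf{X}_{v,l}))=\Theta(\mathbf{X}_{v,l})\leq\tfrac{1}{100}.
\]
Represent $\theta(\mathbf{X}_{v,l})$ by quadruples of tuples of unitary matrices. If the distance were in $(\rho_{l},2\rho_{l})$, then (iii) and the definition of an enclosed quadruple would give $\Theta(\theta(\mathbf{X}_{v,l}))\geq1/5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:paths}]
Suppose first that every $\theta_{t}$ is the identity on $P$. The distance in Lemma \ref{lem:gap} is continuous in $t$ and vanishes at $t=0$. So it never exceeds $\rho_{l}$. Thus $\nn{\theta_{t}(X_{v})-X_{v}}\leq\rho_{l}$ for all $l$, and $\theta_{t}$ is the inclusion.

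Suppose next that $\nn{\theta_{t}(u_{s})-u_{s}}^{2}<\kappa$ for all $s\in\Sigma$ and all $t$. Consider the representation $\sigma_{t}(g)\xi=\theta_{t}(u_{g})\xi u_{g}^{*}$ of $\Gamma$ on $L^{2}(\Q)$. Let $\xi_{t}$ be the projection of $1$ onto its invariant vectors. By \eqref{eq:T}, $\xi_{t}\neq0$ and
\[
\xi_{t}=\lim_{n\to\infty}\Big(\tfrac{1}{2}+\tfrac{1}{2}\avg_{s\in\Sigma}\sigma_{t}(s)\Big)^{n}1,
\]
uniformly in $t$. Hence $\xi_{t}$ is a contraction in $\Q$ and depends $L^{2}$-continuously on $t$.

Since $\xi_{t}^{*}\xi_{t}\in P'\cap\Q=\C$, the element $v_{t}=\xi_{t}/\nn{\xi_{t}}$ is unitary, and $v_{0}=1$. The embeddings $\Ad(v_{t}^{*})\circ\theta_{t}$ form a continuous path and are the identity on $P$. By the first case, $\theta_{t}=\Ad(v_{t})$ on $M$.

In general, divide $[0,1]$ into finitely many intervals on each of which the $\theta_{t}(u_{s})$, $s\in\Sigma$, vary by less than $\sqrt{\kappa}$. Treat these intervals in order. On each one, first conjugate the path by the unitary already found at its left endpoint.
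\end{proof}

\subsection{Free products and derivations.}

To apply Theorem \ref{thm:paths}, we must place a given deformation inside $\Q$. We use Popa's theorem \cite{Popa}: if $B\subset M\subset\Q$ with $M$ separable and $B$ amenable, then there is a Haar unitary in $B'\cap\Q$ which is free from $M$ with amalgamation over $B$. By iteration, the inclusion $M\subset\Q$ extends to an embedding of $M*_{B}(B\bar{\otimes}L(\F_{\infty}))$.

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Let $M=M_{1}*_{B}M_{2}$ with $B$ amenable, and regard $M*_{B}(B\bar{\otimes}L(\F_{2}))$ as a subalgebra of $\Q$. Write the generators of $\F_{2}$ as $e^{\ii h_{1}}$ and $e^{\ii h_{2}}$, with $h_{j}$ uniformly distributed in $[-\pi,\pi]$. The deformation of Ioana, Peterson and Popa \cite{IPP} is the continuous path of embeddings of $M$ determined by
\[
\theta_{t}(x)=e^{\ii th_{j}}\,x\,e^{-\ii th_{j}},\qquad x\in M_{j}.
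\]
By Theorem \ref{thm:paths}, $\nn{\theta_{t}(x)-x}\leq2\nn{v_{t}-1}\Vert x\Vert$. So $\theta_{t}$ tends to the identity uniformly on the unit ball of $M$. By \cite{IPP} (see also \cite{Io}), such uniform convergence implies that a corner of $M$ embeds into $M_{1}$ or into $M_{2}$ inside $M$.

Now let $B=\C$, and say that a corner embeds into $M_{1}$. This means that there are a nonzero projection $p\in M$, a normal $*$-homomorphism $\psi:pMp\to M_{1}$, and a nonzero partial isometry $z\in\psi(p)Mp$ with $\psi(x)z=zx$. Since $M$ is a factor, $z^{*}z=p$.

The projection $e=zz^{*}$ commutes with the diffuse algebra $\psi(pMp)\subset M_{1}$. Therefore $e\in M_{1}$, by \cite[Theorem 1.1]{IPP}. It follows that $eMe=\psi(pMp)e\subset M_{1}$. If $y\in M_{2}$ has trace zero, then $eye$ is orthogonal to $M_{1}$ by freeness, so $eye=0$. Freeness also gives $\nn{eye}=\tau(e)\nn{y}$. Thus $y=0$, and $M_{2}=\C$.
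\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:der}]
Regard $M*L(\F_{\infty})$ as a subalgebra of $\Q$. By Theorem \ref{thm:paths}, $\alpha_{t}=\Ad(v_{t})$ on $M$, with $\nn{v_{t}-1}\to0$. Put $Y_{j,t}=\sum_{k}T_{jk}\#S_{k,t}$. Approximating the $T_{jk}$ by finite sums of elementary tensors in $M\otimes M$, we see that $\nn{Y_{j,t}(v_{t}-1)}\to0$. So \eqref{eq:tangent} gives
\[
t^{-1}[v_{t},Z_{j}]=t^{-1}(\alpha_{t}(Z_{j})-Z_{j})v_{t}=Y_{j,t}+o(1)\quad\textrm{in }L^{2}(\Q).
\]
Let $\Pi_{k,t}$ be the orthogonal projection of $L^{2}(\Q)$ onto the closed span of $MS_{k,t}M$, identified with $L^{2}(M)\otimes L^{2}(M)$. This is a contractive $M$-bimodule map, and $\Pi_{k,t}Y_{j,t}=T_{jk}$. Therefore $\zeta_{t}=t^{-1}\Pi_{k,t}v_{t}$ satisfies $[\zeta_{t},Z_{j}]\to T_{jk}$ for every $j$.
\end{proof}

\end{document}
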